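\documentclass[12pt, reqno, letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[]{$L^2$ curvature bounds and singular sets of manifolds with bounded Bakry-\'Emery Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For noncollapsed $n$-manifolds with bounded Bakry-\'Emery Ricci curvature and bounded potential, we prove an a priori $L^2$ bound on the full curvature tensor. We also show that the set where the $C^{1,\alpha}\cap W^{2,q}$ harmonic radius is at most $r$ has volume $O(r^4)$, and that singular sets of Gromov-Hausdorff limits are $(n-4)$-rectifiable with bounded measure. The exponents are optimal. No bound on the gradient of the potential is assumed, and on closed manifolds of bounded diameter nothing at all is assumed about the potential.

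Compared with the theorems of Q.~S.~Zhang and M.~Zhu, this gains one derivative of the metric, reaches the endpoint of the codimension 4 estimate, and weakens the hypothesis. The proof uses the Bianchi identity and a stopping time argument for the curvature measure. It needs no neck decomposition, and also gives a short proof of the Jiang-Naber estimate from the codimension 4 theorem.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The purpose of this paper is to obtain, from a two-sided bound on the Bakry-\'Emery tensor $\Ric+\nabla^2L$, the sharp regularity estimates that are known under a two-sided bound on $\Ric$.

For noncollapsed manifolds with bounded Ricci curvature, Anderson \cite{And} bounded the $C^{1,\alpha}\cap W^{2,q}$ harmonic radius on balls of almost Euclidean volume. Cheeger-Naber \cite{ChNa2} proved that limits are regular outside a set of codimension 4. Jiang-Naber \cite{JN} then reached the endpoint: the curvature is bounded in $L^2$, and the singular set is $(n-4)$-rectifiable with bounded measure. Cheeger-Jiang-Naber \cite{CJN} gave a second proof of the statement about the singular set.

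In the Bakry-\'Emery case, comparison geometry is due to Wei-Wylie \cite{WW}, among others, and the Cheeger-Colding theory to Wang-Zhu \cite{WZ}. Assuming that $|\Ric+\nabla^2L|$ and $|\nabla L|$ are bounded, Zhang-Zhu \cite{ZZ} proved a lower bound for the $C^\alpha\cap W^{1,q}$ harmonic radius and the codimension 4 theorem. Their regularity is one derivative below Anderson's because they had no control of $\nabla^2L$. Their dimension bound says nothing about the measure of the singular set.

More is known under additional assumptions. If $\Delta L$ is bounded as well, as it is locally on Ricci solitons, then the conformal change used by Z.~Zhang \cite{Zh} produces a metric of bounded Ricci curvature, to which \cite{JN} applies. Tian-Q.~S.~Zhang \cite{TZ} bounded the $C^{1,\alpha}$ harmonic radius for a class of K\"ahler metrics with $C^1$ Ricci potential. Recently Huang-W.~Zhang \cite{HZ} proved the $L^2$ estimate when $\Ric$ is bounded in $L^p$, $p>n/2$, under a strong $\e$-regularity assumption which includes pointwise bounds on $\Rm$, $\nabla\Rm$ and $\nabla^2\Ric$ in almost Euclidean balls. None of these assumptions is made here.

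Our hypothesis is local. Let $(M^n,g)$ be a smooth Riemannian manifold, not necessarily complete, and let $L\in C^\infty(M)$. We assume that $B_2(p)$ has compact closure and that
\begin{equation}\label{H}
|\Ric+\nabla^2L|\le n-1\ \text{ on } B_2(p),\qquad \osc_{B_2(p)}L\le\Lambda .
\end{equation}
A bound on $|\nabla L|$ of course implies the second condition. Fix any $q>2n$.

\begin{definition}
The $W^{2,q}$ harmonic radius $r_h(x)$ is the supremum of those $r$ for which $B_r(x)$ carries harmonic coordinates in which the matrix $g=(g_{ij})$ satisfies
\[
\|g-I\|_{C^0}+r\|\partial g\|_{C^0}+r^{2-n/q}\|\partial^2g\|_{L^q}\le \tfrac1{10}.
\]
The $W^{1,q}$ harmonic radius is defined by the condition $\|g-I\|_{C^0}+r^{1-n/q}\|\partial g\|_{L^q}\le\frac1{10}$.
\end{definition}

The first theorem recovers Anderson's regularity. Here $\omega_n$ is the volume of the Euclidean unit ball.

\begin{theorem}\label{thm harmonic}
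Assume \eqref{H}.

(a) $|\nabla L|\le C(n,\Lambda)$ on $B_{7/4}(p)$.

(b) There is $\delta=\delta(n,q,\Lambda)>0$ such that if $\vol(B_r(p))\ge(1-\delta)\omega_nr^n$ for some $r\le\delta$, then $r_h(p)\ge\delta r$.

(c) If the injectivity radius is at least $i_0$ on $B_1(p)$, then $r_h(p)\ge c(n,q,\Lambda,i_0)>0$.
\end{theorem}

Our main results are the next two theorems, in which $n\ge4$.

\begin{theorem}\label{thm L2}
Assume \eqref{H} and $\vol(B_1(p))\ge v>0$. Then
\[
\int_{B_1(p)}|\Rm|^2\le C(n,v,\Lambda),
\]
and for every $r>0$,
\[
\vol\big(\{x\in B_1(p):\ r_h(x)\le r\}\big)\le C(n,q,v,\Lambda)\,r^4 .
\]
\end{theorem}

\begin{theorem}\label{thm limit}
Let $(M_j,g_j,L_j,p_j)$ satisfy the assumptions of Theorem \ref{thm L2}, and let $(X,p)$ be a Gromov-Hausdorff limit of $(\overline{B_{3/2}(p_j)},p_j)$. Let $\cS$ be the set of points of $B_1(p)$ that have a tangent cone other than $\R^n$.

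(a) $B_1(p)\setminus\cS$ is open, and the convergence there is $C^{1,\alpha}$ for every $\alpha<1$.

(b) $\cS$ is $(n-4)$-rectifiable and $\cH^{n-4}(\cS)\le C(n,v,\Lambda)$.

(c) At $\cH^{n-4}$-a.e.\ point of $\cS$ the tangent cone is unique. It equals $\R^{n-4}\times\R^4/\Gamma$ for a finite group $\Gamma\subset O(4)$ acting freely on $S^3$.
\end{theorem}

Rectifiable means covered, up to a null set, by countably many bi-Lipschitz images of subsets of $\R^{n-4}$. The products of $\R^{n-4}$ with rescaled Eguchi-Hanson metrics show that the exponents $2$ and $4$ in Theorem \ref{thm L2} are optimal, even for $L=0$.

On closed manifolds the hypothesis on $L$ can be removed.

\begin{theorem}\label{thm closed}
If $M^n$ is closed, has diameter at most $D$, and $|\Ric+\nabla^2L|\le n-1$, then $|\nabla L|\le C(n,D)$. Hence the theorems above apply with $\Lambda=\Lambda(n,D)$. In particular, if $n\ge 4$ and $\vol(M)\ge v$, then $\int_M|\Rm|^2\le C(n,v,D)$.
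\end{theorem}

\begin{remark}\label{example}
In the local statements the bound on $\osc L$ cannot be dropped. Let $(N^{n-1},h)$ be complete, with curvature and all its derivatives bounded. On $(-3,3)\times N$ put, for large $K$,
\[
g_K=dx^2+h-\tfrac{2x}{K}\Ric_h,\qquad L=Kx .
\]
Then $\nabla^2L=-\Ric_h$ and $g_K\to dx^2+h$ smoothly, so $|\Ric+\nabla^2L|\to0$ as $K\to\infty$. Now take for $N$ the product of $\R^{n-3}$ with a non-flat two-dimensional cone whose tip is rounded off at smaller and smaller scales. This gives a noncollapsed sequence with $|\Ric+\nabla^2L|\to0$ and $\int_{B_1}|\Rm|^2\to\infty$, whose limit has a singular set of codimension 2. These examples are incomplete. We do not settle the case of complete manifolds with a global bound on $\Ric+\nabla^2L$ and no bound on either $\osc L$ or the diameter.
\end{remark}

In Section 2 we prove Theorem \ref{thm harmonic}. The starting point is a form of Hamilton's soliton identity that holds for every pair $(g,L)$. It shows that $\Delta L$ is controlled by $\Ric+\nabla^2L$ and $\nabla L$, with no loss of derivatives.

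Section 3 contains the estimates on a single scale. In Section 4 we sum them over scales and prove Theorems \ref{thm L2} and \ref{thm limit}. Several ideas there come from earlier work. The sharp cone-splitting estimate, the decay of Hessians and the nondegeneration of splitting maps are those of \cite{CJN}, proved here in the special case that we need. Bounding curvature by the drop of a volume ratio is from \cite{JN}. The induction on the density, and the averaging of that drop against a measure, are from Naber-Valtorta \cite{NV}. What is different is that we run a stopping time argument on the curvature measure itself, divided by its largest density ratio. This replaces neck regions, their Ahlfors regularity, and the superconvexity estimate of \cite{JN}. The results of \cite{ZZ} are used as input; see Theorem \ref{thm ZZ}. Theorem \ref{thm closed} is proved in Appendix A.

\section{Bounds on the potential and on harmonic radius}

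We write
\[
E=\Ric+\nabla^2L,\qquad \Delta_L=\Delta-\nabla L\cdot\nabla,\qquad \dv_L=\dv-\iota_{\nabla L},\qquad dV_L=e^{-L}dV .
\]
Integrals without a stated measure are taken with respect to $dV$. Bochner's formula reads
\begin{equation}\label{bochner}
\tfrac12\Delta_L|\nabla u|^2=|\nabla^2u|^2+\langle\nabla\Delta_Lu,\nabla u\rangle+E(\nabla u,\nabla u).
\end{equation}

\begin{lemma}\label{lem bianchi}
For every $g$ and $L$,
\begin{equation}\label{bianchi}
\nabla(\Delta_LL+\tr E)=2\dv_LE .
\end{equation}
If $|E|\le n-1$, then $w=1+|\nabla L|^2$ and $\hat E=2E-(\tr E)g$ satisfy, with $C_0=C_0(n)$,
\begin{equation}\label{subsolution}
\Delta_Lw\ge|\nabla^2L|^2+2\dv_L\big(\hat E(\nabla L)\big)-C_0w .
\end{equation}
\end{lemma}

\begin{proof}
Let $R$ be the scalar curvature. The contracted Bianchi identity and the Ricci identity give $\dv E=\frac12\nabla R+\nabla\Delta L+\Ric(\nabla L)$. Substituting $R=\tr E-\Delta L$ and $\Ric(\nabla L)=E(\nabla L)-\frac12\nabla|\nabla L|^2$ gives \eqref{bianchi}. Equivalently, $\nabla\Delta_LL=\dv_L\hat E-(\tr E)\nabla L$. Hence, by \eqref{bochner},
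\[
\tfrac12\Delta_Lw=|\nabla^2L|^2+\dv_L(\hat E(\nabla L))-\langle\hat E,\nabla^2L\rangle-(\tr E)|\nabla L|^2+E(\nabla L,\nabla L),
\]
and \eqref{subsolution} follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm harmonic} (a)]
Subtracting a constant, assume $|L|\le\Lambda$. Here $C=C(n,\Lambda)$. By \cite{WW}, distance functions satisfy $\Delta_Ld\le(n-1+4\Lambda)\coth d$ along minimal geodesics in $B_2(p)$. As usual, this comparison gives volume doubling and the Poincar\'e inequality, and hence the local Sobolev inequality \cite{SC}, on balls of radius at most $1/100$ centered in $B_{7/4}(p)$.

Let $B$ be such a ball of radius $1/100$. Let $\phi$ be a cut-off function supported in $B$, with $\phi=1$ on $\frac12B$ and $|\nabla\phi|\le C$. Integrate \eqref{subsolution} against $\phi^4dV_L$ and use $|\nabla w|\le2w^{1/2}|\nabla^2L|$. This gives
\[
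\int\phi^4|\nabla^2L|^2\le C\int\phi^2w .
\]
On the other hand,
\[
\int\phi^4|\nabla L|^4=-\int L\dv(\phi^4|\nabla L|^2\nabla L)\le C\int\big(\phi^4|\nabla L|^2|\nabla^2L|+\phi^3|\nabla L|^3\big).
\]
By Young's inequality, the two estimates imply $\int\phi^4w^2\le C\int\phi^2w$. Therefore $\fint_{\frac12B}w^2\le C$. Finally, \eqref{subsolution} has the form $\Delta_Lw\ge\dv_L(w\xi)-Cw$ with a vector field $|\xi|\le C$. Moser iteration bounds $w$ at the center of $B$.
\end{proof}

We use the following results of Zhang-Zhu.

\begin{theorem}[{\cite[Theorems 1.2 and 1.5]{ZZ}}]\label{thm ZZ}
Consider complete $n$-manifolds with $|E|\le n-1$ and $|\nabla L|\le1$.

(a) There is $\delta_0=\delta_0(n,q)>0$ such that if $\vol(B_{\delta_0}(x))\ge(1-\delta_0)\omega_n\delta_0^n$, then the $W^{1,q}$ harmonic radius at $x$ is at least $c(n,q)>0$. If instead the injectivity radius is at least $i_0$ on $B_{10}(x)$, then the $W^{1,q}$ harmonic radius at $x$ is at least $c(n,q,i_0)>0$.

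(b) If all balls of radius $10$ in a sequence of such manifolds have volume bounded below by a positive constant, then the singular set of any pointed Gromov-Hausdorff limit has Hausdorff dimension at most $n-4$.
\end{theorem}

The next lemma recovers the missing derivative.

\begin{lemma}\label{lem regularity}
Suppose that the $W^{1,q}$ harmonic radius at $x$ exceeds $1$, and that $|E|,|\nabla L|\le\kappa\le n$ on $B_1(x)$. Then in the harmonic coordinates, on $B_{1/4}(x)$,
\[
\|L-L(x)\|_{W^{2,q}}+\|\Ric\|_{L^q}\le C\kappa,\qquad \|g_{ij}\|_{W^{2,q}}\le C,
\]
where $C=C(n,q)$. In particular $r_h(x)\ge c(n,q)$.
\end{lemma}

\begin{proof}
Assume $L(x)=0$. We work on the coordinate ball $D$ of radius $3/4$ about $x$, and shrink it slightly at each application of an interior estimate. Put $S=\Delta_LL+\tr E$. In coordinates, \eqref{bianchi} reads
\[
\partial_jS=2\partial_iE^i_j+\partial g*E+\nabla L*E ,
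\]
where $*$ denotes a contraction with bounded coefficients. So $\|\partial S\|_{W^{-1,q}(D)}\le C\kappa$. Ne\v cas' inequality, which is dual to the solvability of the divergence equation \cite[Section III.3]{Ga}, gives $\|S-\bar S\|_{L^q(D)}\le C\kappa$, where $\bar S$ is the Euclidean mean. For a fixed cut-off function $\phi$, integration by parts gives $|\int\phi S\,dV_L|\le C\kappa$. Hence $|\bar S|\le C\kappa$.

Thus $g^{ij}\partial_i\partial_jL=\Delta L$ has $L^q$ norm at most $C\kappa$. The coefficients are uniformly H\"older continuous, so \cite[Theorem 9.11]{GT} gives $\|L\|_{W^{2,q}}\le C\kappa$. It follows that $\Ric=E-\nabla^2L$ has $L^q$ norm at most $C\kappa$.

Now use the equation $g^{ab}\partial_a\partial_bg_{ij}=-2R_{ij}+\partial g*\partial g$. Its right side is bounded in $L^{q/2}$, and $q/2>n$, so $\partial g$ is bounded. Then the right side is bounded in $L^q$, and $g$ is bounded in $W^{2,q}$. For the last statement, make $g(x)=I$ by a linear change of coordinates and pass to a smaller ball.
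\end{proof}

A conformal change reduces our local hypothesis to a global one.

\begin{lemma}\label{lem local}
Under \eqref{H} there is a complete $(M',g',L')$ which contains $(B_{5/4}(p),g,L)$ and satisfies $|E'|+|\nabla L'|\le C(n,\Lambda)$. If $\vol(B_1(p))\ge v$, then every ball in $M'$ of radius $r\le1$ has volume at least $c(n,v,\Lambda)r^n$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm harmonic} (a), $|\nabla L|\le C$ on $B_{7/4}(p)$. The Cheeger-Colding construction (\cite{ChCo}, \cite[Lemma 1.5]{WZ}), applied on small balls, gives a smooth $\phi$ with values in $[0,1]$, supported in $B_{3/2}(p)$, with $\phi=1$ on $B_{5/4}(p)$ and $|\nabla\phi|+|\Delta\phi|\le C$. On the component $M'$ of $\{\phi>0\}$ containing $p$, put
\[
g'=\phi^{-2}g,\qquad L'=L-(n-2)\log\phi .
\]
Since $\phi$ is Lipschitz, $g'$ is complete. We have
\[
\Ric'=\Ric+(n-2)\phi^{-1}\nabla^2\phi+\big(\phi^{-1}\Delta\phi-(n-1)\phi^{-2}|\nabla\phi|^2\big)g ,
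\]
and the term in $\nabla^2\phi$ is cancelled by the Hessian of $L'$. Therefore
\[
|E'|_{g'}=\phi^2|E'|_g\le C\big(\phi^2|E|+\phi|\Delta\phi|+|\nabla\phi|^2+\phi|\nabla\phi||\nabla L|\big)\le C .
\]
Also $|\nabla L'|_{g'}=\phi|\nabla L'|_g\le C$. Finally, volume comparison along chains of balls gives $\vol(B_r(x))\ge cr^n$ for $x\in B_{3/2}(p)$ and $r\le1/100$. This passes to $g'$, because $\phi$ is comparable to $\phi(x)$ on $B_{c\phi(x)}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm harmonic} (b) and (c)]
Pass to $(M',g',L')$. In (b), rescale so that $r$ becomes $\delta_0$. In (c), rescale by a large factor depending on $n$ and $\Lambda$. In both cases Theorem \ref{thm ZZ} (a) applies, and Lemma \ref{lem regularity} finishes the proof.
\end{proof}

\section{The One-Scale Theorem}

From now on $n\ge4$ and $k=n-4$. Fix $v>0$. For $\kappa>0$, let $\cM(\kappa)$ be the class of complete $(M^n,g,L)$ with
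\[
|E|\le\kappa^2,\qquad|\nabla L|\le\kappa,\qquad \vol(B_r(x))\ge vr^n\ \text{ for all } x\in M,\ r\le1/\kappa .
\]
Replacing $g$ by $t^{-2}g$ maps $\cM(\kappa)$ to $\cM(\kappa t)$. In this section and the next, $C$ and $c$ depend only on $n,q,v$, while $C_\e$ may also depend on a parameter $\e$.

Since $E-dL\otimes dL\ge-2\kappa^2g$, the operator $\Delta_L$ satisfies the condition $CD(-2\kappa^2,n+1)$. So on balls of radius $r\le c/\kappa$ we have the usual tools (see \cite{Li}, \cite{SC}, \cite{WZ}): the Poincar\'e and Sobolev inequalities, mean value and gradient estimates, cut-off functions with $|\nabla\phi|^2+|\Delta_L\phi|\le Cr^{-2}$, and the bound $G\le Cd^{2-n}$ for the Dirichlet Green's function. On each such ball we add a constant to $L$, so that $dV_L$ and $dV$ are comparable. A function $u$ is $L$-harmonic if $\Delta_Lu=0$.

By \cite{WW}, there is $C_1=C_1(n)$ such that $\Delta d\le\frac{n-1}d+C_1\kappa$ for $d\le1/\kappa$. Hence
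\[
\Theta(x,r)=e^{-(C_1+1)\kappa r}\,\frac{\vol(B_r(x))}{\omega_nr^n}
\]
is nonincreasing for $0<r\le1/\kappa$, and $0<\Theta\le e^{-\kappa r}$. It is invariant under rescaling. Put $\e_0=\min(\delta_0/4,1/10)$. By Theorem \ref{thm ZZ} (a) and Lemma \ref{lem regularity},
\begin{equation}\label{eps reg}
\Theta(x,r)\ge1-2\e_0\quad\Longrightarrow\quad r_h(x)\ge cr .
\end{equation}
We define
\[
\rho(x)=\sup\{r\le1/\kappa:\ \Theta(x,r)\ge1-\e_0\},\qquad W(x,t)=\Theta(x,400t)-\Theta(x,800t).
\]
Thus $r_h\ge c\rho$ and $W\ge0$.

We next recall some facts about limits. Under pointed Gromov-Hausdorff convergence in $\cM(1)$, the volume measures converge to $\cH^n$ \cite{WZ}. Let $Y$ be a limit of manifolds $M_j\in\cM(\kappa_j)$ with $\kappa_j\to0$. If $r^{-n}\cH^n(B_r(x))$ is constant in $r$, then $Y$ is a metric cone with vertex $x$ (\cite{WZ}, \cite{DG}). In that case, by cone-splitting (see \cite{ChNa1}), $Y=\R^l\times C(Z)$, where $\R^l\times\{o\}$ is the set of all vertices.

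Near a regular point of $Y$, \eqref{eps reg} and Lemma \ref{lem regularity} give $C^{1,\alpha}$ convergence and $\|\Ric\|_{L^q}\le C\kappa_j$ at the harmonic scale. So the regular part of $Y$ is smooth and Ricci flat.

\begin{lemma}\label{lem model}
If such a cone $Y$ is not $\R^n$ and $l\ge k$, then $Y=Y_\Gamma:=\R^k\times\R^4/\Gamma$, where $\Gamma$ acts freely on $S^3$ and $2\le|\Gamma|\le\omega_n/v$. Let $\Sigma=\R^k\times\{0\}$. There is $c_0=c_0(n,q,v)\in(0,1)$ such that whenever $z_j\to z\in Y_\Gamma$,
\begin{equation}\label{rho}
c_0\,d(z,\Sigma)\le\liminf\rho(z_j)\le\limsup\rho(z_j)\le c_0^{-1}d(z,\Sigma).
\end{equation}
\end{lemma}

\begin{proof}
The vertices are singular, so $l=k$ by Theorem \ref{thm ZZ} (b). Any other singular point would produce a singular set containing $\R^k\times(0,\infty)$, which is excluded by the same theorem. Hence $Z$ is a closed 3-manifold with $\Ric=2$, that is, $Z=S^3/\Gamma$. The bound on $|\Gamma|$ follows from volume convergence. So does \eqref{rho}: the ball of radius $c\,d(z,\Sigma)$ about $z$ is Euclidean, while balls of radius at least $Cd(z,\Sigma)$ have volume ratio at most $3/4$.
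\end{proof}

The following estimate is linear in $W$, which is what makes it summable over scales.

\begin{lemma}\label{lem cone}
Let $M\in\cM(\kappa)$ with $\kappa\le c$, let $x\in M$, and put $d=d(x,\cdot)$. There is a function $b$ on $B_{400}(x)$ with $\Delta_Lb=n$, with $|\nabla b|\le C$ on $B_{200}(x)$, and with
\[
\int_{B_{100}(x)}\Big(\big|b-\tfrac12d^2\big|+|\nabla^2b-g|^2\Big)\le C\big(W(x,1)+\kappa\big).
\]
\end{lemma}

\begin{proof}
Put $m=W(x,1)+\kappa$, and center all balls at $x$. The distribution $\sigma=n+C\kappa-\Delta(d^2/2)$ is a nonnegative measure on $B_{800}$. Testing it with $\max(d,400)^{-n}-800^{-n}$ gives
\[
(400^{-n}-800^{-n})\,\sigma(B_{400})\le n\Big(\frac{\vol(B_{400})}{400^n}-\frac{\vol(B_{800})}{800^n}\Big)+C\kappa\le Cm .
\]
So the measure $n-\Delta_L(d^2/2)$ has total variation at most $Cm$ on $B_{400}$.

Solve $\Delta_Lb=n$ with $f=b-d^2/2\in H^1_0(B_{400})$. Moser iteration gives $|f|\le C$, and the gradient estimate gives $|\nabla b|\le C$ on $B_{200}$. Given a vector field $\xi$ with $|\xi|\le1$, let $\psi\in H_0^1(B_{400})$ solve $\Delta_L\psi=\dv_L\xi$. Again $|\psi|\le C$, so
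\[
\int\langle\xi,\nabla f\rangle\,dV_L=\int\langle\nabla\psi,\nabla f\rangle\,dV_L\le Cm .
\]
Thus $\|\nabla f\|_{L^1}\le Cm$. The same argument with $\Delta_L\psi=\operatorname{sgn}f$ gives $\|f\|_{L^1}\le Cm$.

On $B_{200}$ we have almost everywhere
\[
\big|\tfrac12|\nabla b|^2-b\big|=\big|\tfrac12|\nabla f|^2+d\langle\nabla f,\nabla d\rangle-f\big|\le C(|\nabla f|+|f|).
\]
By \eqref{bochner} and $\Delta b=n+O(\kappa)$,
\[
\Delta_L\big(\tfrac12|\nabla b|^2-b\big)=|\nabla^2b-g|^2+O(\kappa).
\]
Integrating this against a cut-off function with bounded $\Delta_L$ proves the lemma.
\end{proof}

\begin{definition}
Let $0<\delta<10^{-3}$. A $\delta$-configuration consists of a manifold $M\in\cM(\kappa)$ with $\kappa\le\delta^2$, a number $e\le1-\e_0$, and a finite measure $\mu$ concentrated on a Borel set $A\subset M$, such that
\begin{equation}\label{config}
\Theta(z,1/\delta)\ge e-\delta\ \text{ for } z\in A,\qquad \mu(B_t(x))\le t^k\ \text{ for } x\in M,\ t\le1 .
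\end{equation}
For $t\le1$ put
\[
P_t=\{z\in A:\ \Theta(z,\delta t)<e\},\qquad \cE(y,t)=t^{-k}\int_{B_t(y)\cap P_t}W(z,t)\,d\mu(z)+\kappa t .
\]
Given $\e>0$, we call $B_t(y)$ heavy if $\mu(B_t(y)\cap P_t)\ge\e t^k$.
\end{definition}

If $z\in P_t$, then $\Theta(z,\cdot)$ takes values in $[e-\delta,e]$ on $[\delta t,1/\delta]$. In particular $\cE\le2\delta$. Replacing $(g,\mu)$ by $(t^{-2}g,t^{-k}\mu)$, $t\le1$, gives again a $\delta$-configuration. So it is enough to study heavy balls of radius $1$. We fix $c_1=c_0/1000$ and write
\[
H_u(y,t)=t^{2-n}\int_{B_{10t}(y)}|\nabla^2u|^2 .
\]
A dyadic number is a number $2^{-i}$ with $i\ge0$ an integer.

\begin{theorem}[One-Scale Theorem]\label{thm one scale}
There is a dyadic $\lambda=\lambda(n,q,v)<1$ with the following property. For each $\e>0$ there are $C_\e$ and $\eta>0$ such that, if $\delta$ is sufficiently small in terms of $n,q,v,\e$, then every heavy ball $B_1(y)$ in a $\delta$-configuration satisfies the following.

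(a) $\displaystyle\int_{B_1(y)\cap\{\rho\ge c_1/2\}}|\Rm|^2\le C_\e\cE(y,1)$.

(b) If $u$ is $L$-harmonic on $B_{10}(y)$ and $|\nabla u|\le1$, then
\[
H_u(y,\lambda)\le\tfrac12H_u(y,1)+C_\e\cE(y,1).
\]

(c) There is an $L$-harmonic map $u:B_{50}(y)\to\R^k$ with $|\nabla u|\le C$ and
\[
\int_{B_{50}(y)}|\nabla^2u|^2\le C_\e\delta,\qquad\int_{B_{50}(y)}|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}|\le C_\e\sqrt\delta .
\]

(d) Let $u:B_{10}(y)\to\R^k$ be $L$-harmonic, with $H_u(y,1)\le\eta$ and $\fint_{B_{10}(y)}|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}|\le\eta$. If $\frac1{10}\le d(y,y')\le2$ and $\rho(y),\rho(y')\le10c_1$, then $|u(y)-u(y')|\ge\frac12d(y,y')$.
\end{theorem}

When $k=0$, the maps $u$ in (c) and (d) are constant, and (d) says that no such $y'$ exists.

\begin{proof}
The number $\lambda$ is chosen in Step 3. Suppose the theorem fails for some $\e$. Then there are $\delta_j$-configurations with $\delta_j\to0$, and heavy balls $B_1(y_j)$, for which one fixed assertion fails with $C_\e=j$ and $\eta=1/j$. Write $\cE_j=\cE(y_j,1)$. We pass to subsequences freely, and assume $(M_j,y_j)\to(Y,y)$. Constants $C'$ may depend on the sequence but not on $j$. We often omit the index $j$.

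\medskip
\noindent{\it Step 1: the limit space.}
Let $P'$ be the set of $z\in B_1(y_j)\cap P_1$ with $W(z,1)\le2\cE_j/\e$. By Chebyshev's inequality, $\mu(P')\ge\e/2$. The measures $\mu|_{P'}$ converge to a nonzero measure $\mu_\infty$ with $\mu_\infty(B_t)\le t^k$. At every point of its support, the volume ratio is equal to $\lim e_j<1$ at all radii. So $Y$ is a cone other than $\R^n$, and $\mu_\infty$ is supported on the set $\R^l$ of vertices.

Affine subspaces of dimension less than $k$ are null for $\mu_\infty$. Hence the support contains affinely independent points $x_0,\dots,x_k$, and $Y=Y_\Gamma$ by Lemma \ref{lem model}. Choose $x_{a,j}\in P'$ converging to $x_a$. Let $b_a$ be the functions of Lemma \ref{lem cone} centered at these points, and put
\[
T_a=\nabla^2b_a-g\quad(0\le a\le k),\qquad \ell_a=b_a-b_0\quad(1\le a\le k).
\]
The $\ell_a$ are $L$-harmonic, and
\begin{equation}\label{sharp}
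\int_{B_{99}(y_j)}|T_a|^2+\int_{B_{99}(y_j)}|\nabla^2\ell_a|^2\le C'\cE_j .
\end{equation}
The $b_a$ have bounded gradients and converge uniformly to $\frac12d(x_a,\cdot)^2$. Away from $\Sigma$, Lemma \ref{lem regularity} and elliptic estimates bound them locally in $W^{3,q}$, so the convergence there is $C^2$. In particular, the $\ell_a$ converge to affine functions of the $\R^k$ factor with linearly independent gradients.

We also need compactness for $L$-harmonic functions $w_j$ with $\int_{B_8(x_{0,j})}|\nabla w_j|^2\le C$. These have $|\nabla w_j|\le C$ on $B_7(x_{0,j})$. After subtracting constants, they subconverge uniformly, and in $C^2$ away from $\Sigma$. The limit lifts to a $\Gamma$-invariant harmonic function on the Euclidean ball of radius $7$, since a plane of codimension 4 is removable for bounded harmonic functions. Integrals of continuous functions of the gradients converge, because thin tubes about $\Sigma$ have small volume.

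\medskip
\noindent{\it Step 2: proof of (a).}
By \eqref{rho}, there are cut-off functions $\phi$ with $|\nabla\phi|\le C'$ which equal $1$ on $B_1(y_j)\cap\{\rho\ge c_1/2\}$, and whose supports converge into a compact subset of $B_2(y)\setminus\Sigma$. On these supports
\begin{equation}\label{regular bounds}
|\nabla^2b_a|\le C',\qquad\|\nabla^3b_a\|_{L^2}\le C',\qquad\|\Ric\|_{L^2}\le C'\kappa_j .
\end{equation}
On the Euclidean cover, the limit of $\nabla b_a$ at a point $z\notin\Sigma$ is $z-x_a$. So the $n-3$ vectors $\nabla b_a$ are uniformly linearly independent on the support of $\phi$. Their orthogonal complement has dimension 3, and in dimension 3 an algebraic curvature tensor is determined by its Ricci contraction. Therefore
\begin{equation}\label{algebra}
|\Rm|^2\le C'\Big(\sum_a|\Rm(\cdot,\cdot,\cdot,\nabla b_a)|^2+|\Ric|^2\Big).
\end{equation}

Fix $a$ and write $b=b_a$, $T=T_a$. The Ricci identity says $\nabla_\alpha T_{\beta\gamma}-\nabla_\beta T_{\alpha\gamma}=\pm R_{\alpha\beta\gamma\tau}\nabla_\tau b$. Hence
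\[
\int\phi^2|\Rm(\cdot,\cdot,\cdot,\nabla b)|^2=2\Big|\int T_{\beta\gamma}\nabla_\alpha\big(\phi^2R_{\alpha\beta\gamma\tau}\nabla_\tau b\big)\Big| .
\]
The terms in which the derivative falls on $\phi^2$ or $\nabla b$ are at most $C'\int|T|\,\phi|\Rm|$. In the remaining term, substitute $\nabla_\alpha R_{\alpha\beta\gamma\tau}=\pm(\nabla_\gamma R_{\beta\tau}-\nabla_\tau R_{\beta\gamma})$ and integrate by parts once more. By \eqref{regular bounds}, the result is at most $C'\kappa_j$. With \eqref{sharp} and \eqref{algebra} we obtain
\[
\|\phi\Rm\|_{L^2}^2\le C'\cE_j^{1/2}\|\phi\Rm\|_{L^2}+C'\kappa_j .
\]
So $\|\phi\Rm\|_{L^2}^2\le C'\cE_j$, and (a) holds for large $j$.

\medskip
\noindent{\it Step 3: proof of (b).}
Write $H(t)$ for $H(y_j,t)$, and suppose that $H_{u_j}(\lambda)>\frac12H_{u_j}(1)+j\cE_j$. Choose constants $\beta_a$ so that $w_j=u_j-\sum\beta_a\ell_a$ satisfies
\[
\int_{B_4(x_{0,j})}\langle\nabla w_j,\nabla\ell_a\rangle=0,\qquad1\le a\le k .
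\]
Then $|\beta_a|\le C'$. By \eqref{sharp}, the squared $L^2$ norm of $\nabla^2(u_j-w_j)$ is $o(H_{u_j}(\lambda))$. So for large $j$,
\begin{equation}\label{no decay}
H_{w_j}(\lambda)\ge\tfrac13H_{w_j}(1)>0 .
\end{equation}
Multiply $w_j$ by a constant so that $\int_{B_4(x_{0,j})}|\nabla w_j|^2+H_{w_j}(1)=1$. The Poincar\'e inequality for $|\nabla w_j|$ gives $\int_{B_8(x_{0,j})}|\nabla w_j|^2\le C$. Let $w$ be the limit given by Step 1, and $\tilde w$ its lift.

The mean of $\nabla\tilde w$ over the Euclidean ball of radius $4$ is zero. Indeed, its $\R^k$ component vanishes by the choice of $\beta_a$, and its $\R^4$ component is fixed by $\Gamma$. By the Euclidean Poincar\'e inequality and Fatou's lemma,
\[
\lim\int_{B_4(x_{0,j})}|\nabla w_j|^2\le C\liminf H_{w_j}(1).
\]
In view of the normalization, $\liminf H_{w_j}(1)\ge c$.

On the other hand, $|\nabla w|^2$ is $C$-Lipschitz on $B_3(x_0)$, because $\tilde w$ is harmonic. Let $\gamma$ be its value at $y$, and assume $\lambda\le1/20$. Take a cut-off function $\phi$ supported in $B_{20\lambda}(y_j)$, equal to $1$ on $B_{10\lambda}(y_j)$, with $|\Delta_L\phi|\le C\lambda^{-2}$. By \eqref{bochner},
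\[
2\int\phi|\nabla^2w_j|^2dV_L\le\int|\Delta_L\phi|\,\big||\nabla w_j|^2-\gamma\big|\,dV_L+o(1)\le C\lambda^{n-1}+o(1).
\]
Thus $\limsup H_{w_j}(\lambda)\le C\lambda$. The constants $c$ and $C$ here do not depend on the sequence or on $\lambda$. So we can fix $\lambda=\lambda(n,q,v)$ small enough to contradict \eqref{no decay}.

\medskip
\noindent{\it Step 4: proof of (c) and (d).}
The matrices $\fint_{B_{60}(y_j)}\langle\nabla\ell_a,\nabla\ell_b\rangle$ converge to a positive definite matrix. So there are linear combinations $u_a$ of the $\ell_a$, with coefficients at most $C'$, such that $\fint_{B_{60}(y_j)}\langle\nabla u_a,\nabla u_b\rangle=\delta_{ab}$. The mean value inequality gives $|\nabla u|\le C$ on $B_{50}(y_j)$. The other estimates in (c) follow for large $j$ from \eqref{sharp} and the Poincar\'e inequality.

Finally, suppose that maps $u_j$ and points $y_j'$ violate (d) with $\eta=1/j$. The limit $u$ of the $u_j$ on $B_7(x_0)$ lifts to a $\Gamma$-invariant affine map with orthonormal gradients. It is therefore the projection onto $\R^k$ followed by an isometry. By \eqref{rho}, both $y$ and $y'=\lim y'_j$ lie within $1/100$ of $\Sigma$. Hence
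\[
|u(y)-u(y')|\ge d(y,y')-\tfrac1{50}\ge\tfrac45d(y,y')>0,
\]
which is a contradiction for large $j$.
\end{proof}

\section{The Packing Theorem and proofs of Theorems \ref{thm L2} and \ref{thm limit}}

In this section $t$ and $t'$ are dyadic. Consider a $\delta$-configuration with $A$ contained in a unit ball $B_1(x)$, so that $\mu(A)\le1$. For $z\in A$, the intervals $[400t,800t]$ do not overlap, and $\Theta(z,\cdot)$ lies in $[e-\delta,e]$ on those for which $z\in P_t$. By monotonicity,
\begin{equation}\label{carleson}
\sum_t\int_{P_t}W(z,t)\,d\mu(z)\le\delta .
\end{equation}
For $y\in A$, define the stopping scale $s(y)$ to be the largest $t$ for which $B_t(y)$ is not heavy. Put $s(y)=0$ if there is no such $t$.

\begin{theorem}[Packing Theorem]\label{thm packing}
Given $\e>0$, let $\delta$ be sufficiently small in terms of $n,q,v,\e$. Then there are a set $\cG\subset A$ with $\mu(A\setminus\cG)\le\e$ and a $C$-Lipschitz map $u:B_1(x)\to\R^k$ with the following properties.

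(a) If $y,y'\in\cG$, $t>s(y)$, $\frac t{10}\le d(y,y')\le2t$ and $\rho(y),\rho(y')\le10c_1t$, then
\[
|u(y)-u(y')|\ge\tfrac12d(y,y').
\]

(b) Let $Q\subset\cG$ be a set in which every point $y$ satisfies $s(y)=1$ or $\rho(y)\le c_1s(y)$. Then $Q$ is covered by balls $B_{s(y_i)}(y_i)$, $y_i\in Q$, with $\sum_is(y_i)^k\le C$.

The constants $C$ do not depend on $\e$.
\end{theorem}

\begin{proof}
Put $J(y)=\sum_t\cE(y,t)$. By Fubini's theorem, \eqref{config} and \eqref{carleson},
\[
\int J\,d\mu\le\sum_tt^{-k}\int_{P_t}W(z,t)\,\mu(B_t(z))\,d\mu(z)+2\kappa\le2\delta .
\]
So $\cG=\{y\in A:J(y)\le\sqrt\delta\}$ satisfies $\mu(A\setminus\cG)\le2\sqrt\delta\le\e$. If $s\equiv1$ on $A$, take $u=0$; then (a) is vacuous. Otherwise some ball $B_1(y_0)$ with $y_0\in A$ is heavy, and we take $u$ from Theorem \ref{thm one scale} (c). It is defined on $B_{20}(y)$ for every $y\in A$.

{\it Proof of (a).} Let $y\in\cG$ and $t>s(y)$. All the balls $B_{t'}(y)$ with $t\le t'\le1$ are heavy. Theorem \ref{thm one scale} (b), rescaled, gives
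\[
H_u(y,\lambda t')\le\tfrac12H_u(y,t')+C_\e\cE(y,t')
\]
for these $t'$. Also $H_u(y,t')\le C_\e\delta$ for $\lambda\le t'\le1$. Summing and absorbing, we get
\begin{equation}\label{hessian sum}
\sum_{t\le t'\le1}H_u(y,t')\le C_\e\big(\delta+J(y)\big)\le C_\e\sqrt\delta .
\end{equation}

Let $f=\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}$. By \eqref{bochner}, $|\Delta_Lf|\le C(|\nabla^2u|^2+\kappa^2)$. On $B_{20}(y)$ write $f=f_0+f_1$, where $f_0$ is $L$-harmonic and $f_1$ is the Green potential of $-\Delta_Lf$. The bound $G\le Cd^{2-n}$ gives
\[
\fint_{B_{10t}(y)}|f_1|\le C\int_{B_{20}(y)}\max\big(t,d(y,\cdot)\big)^{2-n}|\Delta_Lf|\le C_\e\sqrt\delta .
\]
For the last inequality we decomposed into dyadic annuli and used \eqref{hessian sum} and Theorem \ref{thm one scale} (c). By the mean value inequality,
\[
\sup_{B_{10}(y)}|f_0|\le C\int_{B_{20}(y)}\big(|f|+|\Delta_Lf|\big)\le C_\e\sqrt\delta .
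\]
Hence $H_u(y,t)$ and $\fint_{B_{10t}(y)}|f|$ are at most $\eta$ when $\delta$ is small. Theorem \ref{thm one scale} (d), applied to $B_t(y)$, gives (a).

{\it Proof of (b).} The points of $Q$ with $s=1$ are covered by the unit balls about a maximal $1$-separated subset, and there are at most $C$ of these. At the other points $0<s\le1/2$. By the Vitali covering lemma, they are covered by balls $B_{s_i}(y_i)$, $s_i=s(y_i)$, such that the balls $B_{s_i/5}(y_i)$ are disjoint.

Let $i\ne j$ and $d=d(y_i,y_j)$, so that $(s_i+s_j)/5\le d<2$. Let $t$ be the smallest dyadic number with $t\ge\max(2s_i,d/2)$. Then $t>s_i$ and $t/10\le d\le2t$. Moreover $s_j\le5d\le10t$, so $\rho(y_i),\rho(y_j)\le10c_1t$. By (a),
\[
|u(y_i)-u(y_j)|\ge(s_i+s_j)/10 .
\]
Thus the balls $B_{s_i/10}(u(y_i))$ are disjoint and lie in a ball of radius $C$ in $\R^k$. This gives $\sum s_i^k\le C$. When $k=0$, it shows that there is at most one index $i$.
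\end{proof}

\begin{proof}[Proof of Theorem \ref{thm L2}]
By Lemma \ref{lem local} and a fixed rescaling, we may assume that $M\in\cM(1)$, with a new value of $v$ depending on $n,v,\Lambda$. Fix $r>0$, and let $\nu$ be the restriction of
\[
\big(|\Rm|^2+r^{-4}\mathbf 1_{\{\rho\le r\}}\big)\,dV
\]
to an arbitrary bounded open set. We will prove that
\begin{equation}\label{morrey}
\nu(B_s(x))\le Cs^k\qquad\text{for all } x\in M,\ s\le1,
\end{equation}
with $C$ independent of $r$ and of that set. Since $r_h\ge c\rho$, this implies the theorem. (For the curvature estimate, take for instance $q=3n$.)

The constant $\e=\e(n,q,v)$ will be fixed below, and $\delta$ is chosen so that Theorems \ref{thm one scale} and \ref{thm packing} hold. For $e\le1-\e_0$ define
\[
N(e)=\sup_{x\in M,\ 0<s\le\delta^2}s^{-k}\,\nu\big(B_s(x)\cap\{\Theta(\cdot,s/\delta)\ge e\}\big).
\]
This is finite, because $\nu$ has bounded density with respect to $dV$.

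{\bf Claim 1:} $N(1-\e_0)\le C$.

On the set in question $\rho\ge s$. It is therefore covered by at most $C$ harmonic charts of size $cs$, on each of which $\int|\Rm|^2\le Cs^k$. It meets $\{\rho\le r\}$ only if $s\le r$, and then $r^{-4}\vol(B_s(x))\le Cs^k$.

{\bf Claim 2:} $N(e-\delta)\le C_\e+C\e^{-1}\delta^{-2n}N(e)$.

Write $N=N(e-\delta)$, and assume $N>0$. Fix $x$ and $s\le\delta^2$, and rescale so that $s=1$. This multiplies $\nu$ by $s^{-k}$ and replaces $r$ by $r/s$; we keep the same notation. Put
\[
A=B_1(x)\cap\{\Theta(\cdot,1/\delta)\ge e-\delta\},\qquad\mu=N^{-1}\nu|_A .
\]
By the definition of $N$ and the monotonicity of $\Theta$, this is a $\delta$-configuration.

On $A\setminus P_t$ we have $\Theta(\cdot,\delta t)\ge e$. Covering $B_t(y)$ by $C\delta^{-2n}$ balls of radius $\delta^2t$, we find
\[
\mu(B_t(y)\setminus P_t)\le C\delta^{-2n}N(e)N^{-1}t^k .
\]
If $C\delta^{-2n}N(e)N^{-1}>\e$, the claim holds. So we may assume that
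\begin{equation}\label{light}
\mu(B_t(y))\le2\e t^k\quad\text{whenever } B_t(y) \text{ is not heavy.}
\end{equation}

Since $\mu$ has bounded density and $k<n$, every stopping scale is positive. For each $t$ put
\[
U_t=\{y\in A:\ s(y)=t/2,\ \rho(y)>c_1t/2\},\qquad U=\bigcup_tU_t .
\]
Theorem \ref{thm packing} (b) applies to $Q=\cG\setminus U$. Together with \eqref{light}, it gives
\begin{equation}\label{small part}
\mu(A\setminus U)\le C_2\e,\qquad C_2=C_2(n,q,v).
\end{equation}

To estimate $\nu(U_t)$, choose a maximal $t$-separated set $\{y_i\}\subset U_t$. The balls $B_t(y_i)$ cover $U_t$, are heavy, and have bounded overlap. As $\mu(A)\le1$, there are at most $C_\e t^{-k}$ of them. By Theorem \ref{thm one scale} (a),
\[
\int_{U_t}|\Rm|^2\le C_\e\sum_it^k\cE(y_i,t)\le C_\e\Big(\int_{P_t}W(z,t)\,d\mu(z)+\kappa t\Big).
\]
By \eqref{carleson}, the sum over $t$ is at most $C_\e$. Moreover $\vol(U_t)\le C_\e t^4$, and $U_t$ meets $\{\rho\le r\}$ only if $t<2r/c_1$. Hence $r^{-4}\vol(U\cap\{\rho\le r\})\le C_\e$. With \eqref{small part}, we conclude that
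\[
\nu(A)\le C_2\e N+C_\e .
\]
Fix $\e=1/(2C_2)$ and take the supremum over $x$ and $s$. Since $N$ is finite, $N\le2C_\e$. This proves Claim 2.

The numbers $\e$ and $\delta$ now depend only on $n,q,v$, and not on $e$. Starting from Claim 1 and applying Claim 2 at most $1+1/\delta$ times, we bound $N(e)$ for some $e\le0$. This is \eqref{morrey} for $s\le\delta^2$. Larger $s$ are handled by covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm limit}]
The statements are local. By Lemma \ref{lem local}, we may assume that $X$ is a limit of manifolds $M_j\in\cM(1)$, and we let $\cS$ be its whole singular set. Define $\Theta$ on $X$ by means of $\cH^n$. It is the limit of the corresponding functions on $M_j$.

If $\Theta(x,0+)>1-2\e_0$, then by \eqref{eps reg} the convergence is $C^{1,\alpha}$ near $x$, and $x$ is regular. At a regular point $\Theta(x,0+)=1$, so this argument applies with every $q$. This proves (a), and shows that $\Theta(\cdot,0+)\le1-2\e_0$ on $\cS$.

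\medskip
\noindent{\it Step 1: the measure bound.}
Let $z\in\cS$, $z_j\to z$, and let $r$ be small. For large $j$, comparing the volumes of nested balls gives $\Theta(\cdot,r)<1-\e_0$ on $B_{cr}(z_j)$. So $\rho\le r$ on this ball. By \eqref{morrey}, an $r$-separated subset of $\cS\cap B_s(x)$ has at most $C(s/r)^k$ points when $r\le s\le 1$. Therefore
\begin{equation}\label{growth}
\cH^k(\cS\cap B_s(x))\le Cs^k,\qquad x\in X,\ s\le1 .
\end{equation}

\medskip
\noindent{\it Step 2: rectifiability.}
By exhaustion, it suffices to show that every Borel set $F\subset\cS$ with $\cH^k(F)>0$ has a subset of positive measure that embeds bi-Lipschitzly in $\R^k$. Let $\e$ be small, to be fixed below, and take $\delta\le\min(\e_0,c_1)$ as in Theorem \ref{thm packing}. After shrinking $F$, we may assume that it is compact, and that for some $e\le1-\e_0$ and $s_0>0$,
\[
e-\delta<\Theta(z,s)<e\qquad\text{for } z\in F,\ 0<s\le s_0 .
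\]
By the upper density theorem \cite[2.10.19]{Fe}, there are $x\in F$ and $s\le\min(\delta s_0,\delta^2)$ with $\cH^k(F\cap B_{s/2}(x))\ge cs^k$. Rescale so that $s=1$, and replace $F$ by $F\cap\overline{B_{1/2}(x)}$. Let $x_j\to x$.

We transfer $\cH^k|_F$ to $M_j$ as follows. Choose $\tau_j\to0$ larger than the error of the Gromov-Hausdorff approximation, and partition $F$ into finitely many Borel sets of diameter at most $\tau_j$. Spread the mass of each set uniformly over a ball of radius $\tau_j$ about a corresponding point of $M_j$. By \eqref{growth}, the resulting measure gives mass at most $Cr^k$ to balls of radius $r\in[\tau_j,1]$. Its density is at most $C\tau_j^{k-n}$, so the same bound holds for $r\le\tau_j$. Dividing by $C$, we obtain measures $\mu_j$ which satisfy the growth condition in \eqref{config} and converge to a multiple $\mu$ of $\cH^k|_F$. Here $\mu(F)\ge c_2$, with $c_2>0$ independent of $\e$.

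Let $A_j\subset B_1(x_j)$ be the support of $\mu_j$. For large $j$, volume convergence shows that we have a $\delta$-configuration. It also shows that there are dyadic $t_j\to0$ with $\Theta(\cdot,\delta t_j)<e$ on $A_j$. Thus $P_t=A_j$ for $t\ge t_j$, and $\rho\le c_1t_j$ on $A_j$.

Let $\cG_j$ and $u_j$ be given by Theorem \ref{thm packing}. Part (b) of that theorem shows that $\{y\in\cG_j:s(y)\ge t_j\}$ has measure at most $C\e$. So for $\e$ small, the set $\cG_j'=\{y\in\cG_j:s(y)<t_j\}$ has measure at least $c_2/2$. If $y,y'\in\cG'_j$ and $d(y,y')\ge t_j$, then part (a), with $t\le d(y,y')<2t$, gives $|u_j(y)-u_j(y')|\ge\frac12d(y,y')$. Along a subsequence, the closures of $\cG_j'$ converge to a compact set $\cG\subset F$ with $\mu(\cG)\ge c_2/2$. The maps $u_j$ converge to a map that is bi-Lipschitz on $\cG$. This proves (b).

\medskip
\noindent{\it Step 3: tangent cones.}
By Egorov's theorem, $\cS$ is up to a null set a countable union of compact sets $F$ on which $\Theta(\cdot,s)\to\Theta(\cdot,0+)$ uniformly. In particular $\Theta(\cdot,0+)$ is continuous on $F$. Since $F$ is rectifiable, it has positive lower $k$-density at almost every $x\in F$ \cite{Ki}.

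Let $Y$ be a tangent cone at such a point. It is a limit of manifolds in $\cM(\kappa_j)$ with $\kappa_j\to0$. The rescalings of $\cH^k|_F$ subconverge to a nonzero measure on $Y$ with the growth bound \eqref{growth}. At each point of its support, the volume ratio equals $\Theta(x,0+)$ at all radii, so the point is a vertex. Hence the set of vertices has dimension at least $k$, and $Y=Y_\Gamma$ by Lemma \ref{lem model}. The set of tangent cones at $x$ is connected, and there are only finitely many spaces $Y_\Gamma$ with $|\Gamma|\le\omega_n/v$. This proves (c).
\end{proof}

\appendix
\section{}

In this appendix we prove Theorem \ref{thm closed}. Constants depend only on $n$ and $D$. Normalize $L$ so that $m=dV_L$ is a probability measure. Let $p_t$ be the heat kernel of $\Delta_L$ with respect to $m$.

Two consequences of $E\ge-(n-1)g$ and the diameter bound hold with no assumption on $L$. The first nonzero eigenvalue of $-\Delta_L$ is at least $c>0$ \cite{BQ}. Also, Wang's Harnack inequality \cite{Wa} states that
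\[
(e^{t\Delta_L}f(x))^2\le e^{C/t}\,e^{t\Delta_L}(f^2)(y)\qquad\text{for } x,y\in M,\ t\le1 .
\]
Integrating in $y$ bounds $e^{t\Delta_L}$ from $L^2(m)$ to $L^\infty$. Hence
\begin{equation}\label{ultra}
p_t\le e^{C/t},\qquad 0<t\le1 .
\end{equation}

We first bound $\nabla L$ in $L^2(m)$. Pairing \eqref{bianchi} with $\nabla L$ gives
\[
\int(\Delta_LL)^2dm=\int\big(2\langle E,\nabla^2L\rangle-(\tr E)\Delta_LL\big)\,dm .
\]
By the spectral gap and the integral of \eqref{bochner}, the $L^2(m)$ norms of $\nabla L$ and $\nabla^2L$ are at most $C\|\Delta_LL\|_{L^2(m)}$. Thus $\|\Delta_LL\|_{L^2(m)}\le C$, and $w=1+|\nabla L|^2$ satisfies $\int w\,dm\le C$.

Let $K=\max|\nabla L|$, attained at $x$. We may assume $K\ge1$. Put
\[
I(t)=\int\frac{|\nabla_yp_t(x,y)|^2}{p_t(x,y)}\,dm(y),
\]
so that $\int|\nabla_yp_t|\,dm\le I(t)^{1/2}$. By \eqref{subsolution} and integration by parts,
\[
\frac d{dt}\big(e^{C_0t}e^{t\Delta_L}w(x)\big)\ge-CK\,I(t)^{1/2},\qquad 0<t\le1 .
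\]
Integrating and using \eqref{ultra}, we get
\begin{equation}\label{duhamel}
K^2\le w(x)\le C+CK\int_0^1I(t)^{1/2}dt .
\end{equation}

We estimate $I$ in two ways. Since $\Delta_L$ satisfies $CD(-CK^2,n+1)$, the Li-Yau inequality \cite{Li} gives $|\nabla\log p_t|^2-2\partial_t\log p_t\le C(t^{-1}+K^2)$. Integrating against $p_t\,dm$ yields $I(t)\le C(t^{-1}+K^2)$. On the other hand, the entropy $\int p_t\log p_t\,dm$ has derivative $-I(t)$, and lies between $0$ and $C/t$ by \eqref{ultra}. So $\int_\tau^1I\,dt\le C/\tau$. Taking $\tau=K^{-2/3}$, we obtain
\[
\int_0^1I(t)^{1/2}dt\le C\big(\tau^{1/2}+K\tau+\tau^{-1/2}\big)\le CK^{1/3}.
\]
Now \eqref{duhamel} gives $K^2\le C+CK^{4/3}$, and so $K\le C$. The bound on $\int_M|\Rm|^2$ follows from volume comparison and Theorem \ref{thm L2}. \qed

\end{document}
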